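\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bk}{\mathbf{k}}

\title{Intersection exponents for loop-erased walks\\and cut points in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Lawler proved in 1998 that two independent loop-erased random walks on $\Z^4$ intersect infinitely often. We determine the rate. The probability that they have met only at the origin by time $n$ is asymptotic to a constant multiple of $(\log n)^{-1/6}$, and their number of common points, divided by $(\log n)^{1/3}$, converges in law to a multiple of the square of a normal random variable. We obtain corresponding results for every pairing of the range, the loop-erasure and the set of cut points. In particular, two simple random walks have no common cut point by time $n$ with probability asymptotic to a constant multiple of $(\log\log n)^{-1/2}$.
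\end{abstract}

\tableofcontents

\section{Introduction}

Four is the critical dimension for intersections of random walk paths. Two independent simple random walks on $\Z^4$ meet infinitely often \cite{ET}, but they avoid each other for $n$ steps with probability of order $(\log n)^{-1/2}$ \cite{Lbook,Lslow}. If the loops of one walk are erased, the exponent becomes $1/3$. This was established by Lawler \cite{Llog}, and sharpened to exact asymptotics by Lawler, Sun and Wu \cite{LSW}. Much less is known when both walks are loop-erased. Lyons, Peres and Schramm \cite[Question 6.3]{LPS} asked whether the loop-erasures of two infinitely intersecting Markov chains must themselves intersect infinitely often. For $\Z^3$ this was recently confirmed by Cai \cite{Cai}. For $\Z^4$ it is a theorem of Lawler \cite{L98}, who showed that even the cut points of the two walks meet infinitely often. To our knowledge, the non-intersection exponent of two loop-erased walks in $\Z^4$ has remained undetermined since then, as has the corresponding rate for cut points. The difficulty is that the known four-dimensional exponents are obtained by freezing one path and studying the escape probability of the other by potential theory, which requires the second path to be a simple random walk. This article solves both problems, with exact asymptotics, and identifies the limit law of the number of intersections.

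We begin with some definitions. A path $\omega=(\omega_j)$ is a finite or infinite nearest-neighbour sequence in $\Z^4$ that visits each site finitely often. We write $\omega[a,b]$ both for the subpath between times $a$ and $b$ and for its set of sites, and $\omega(k,\infty)$ for the set of sites visited strictly after time $k$. A time $k$ is a \emph{cut time} if $\omega[0,k]\cap\omega(k,\infty)=\emptyset$; thus the final time of a finite path is a cut time. We associate three sets with $\omega$: its range $\sR(\omega)$, the set $\sL(\omega)$ of sites on its chronological loop-erasure, and the set of cut points
\[\sC(\omega):=\{\omega_k:\ k\text{ is a cut time of }\omega\}.\]
These satisfy $\sC(\omega)\subseteq\sL(\omega)\subseteq\sR(\omega)$. Let $S$ and $S'$ be independent simple random walks on $\Z^4$ started from $0$. For $\alpha,\beta\in\{\sR,\sL,\sC\}$, set
\[\alpha_n(S):=\big(\alpha(S)\cap S[0,n]\big)\setminus\{0\},\qquad N_n^{\alpha\beta}:=\left|\alpha_n(S)\cap\beta_n(S')\right|.\]
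Finally, let $\delta_\sR:=0$, $\delta_\sL:=1/3$, $\delta_\sC:=1/2$, and
\[\theta_{\alpha\beta}:=\frac{1-\delta_\alpha-\delta_\beta}{2},\qquad
\varphi_{\alpha\beta}(n):=\begin{cases}(\log n)^{2\theta_{\alpha\beta}},&(\alpha,\beta)\neq(\sC,\sC),\\ \log\log n,&(\alpha,\beta)=(\sC,\sC).\end{cases}\]
The values of the exponents are as follows.
\[\begin{array}{c|cccccc}
\alpha\beta&\sR\sR&\sR\sL&\sR\sC&\sL\sL&\sL\sC&\sC\sC\\\hline
\theta_{\alpha\beta}&1/2&1/3&1/4&1/6&1/12&0
\end{array}\]

\begin{theorem}\label{mr1}
For all $\alpha,\beta\in\{\sR,\sL,\sC\}$, there is a constant $a_{\alpha\beta}\in(0,\infty)$ such that
\[P\left(N_n^{\alpha\beta}=0\right)\sim a_{\alpha\beta}\,\varphi_{\alpha\beta}(n)^{-1/2}\qquad\text{as }n\to\infty.\]
In particular, $P(N_n^{\sL\sL}=0)\sim a_{\sL\sL}(\log n)^{-1/6}$ and $P(N_n^{\sC\sC}=0)\sim a_{\sC\sC}(\log\log n)^{-1/2}$.
\end{theorem}

\begin{remark}
The first two exponents in the table are those of \cite{Lbook,Lslow,Llog,LSW}, which we recover in the course of the argument. The contribution of Theorem \ref{mr1} is the other four cases.
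\end{remark}

The proof rests on two relations. Let $e(n)$ be the probability in Theorem \ref{mr1}, and let $h(n)$ be the probability that a new common point appears between times $n$ and $2n$. Cutting both walks at the last such point produces four independent walks, and we show that $h(n)$ is essentially a constant multiple of the probability $\Pi(n)$ that these obey certain avoidance constraints. The second relation says that, in any such system of constraints, the rates of violation at a given scale add up. It yields that $\Pi(n)$ is asymptotically proportional to $\rho_\alpha(n)\rho_\beta(n)e(n)^2$, where $\rho_\alpha(n)$ plays the role of the density of $\alpha(S)$ along the walk. It also yields that $e(n)$ decreases at relative rate $h(n)$. Thus $e(n)^{-2}$ increases by about a constant times $\rho_\alpha(n)\rho_\beta(n)$ when $n$ is doubled, and this recursion can be solved.

The idea of closing a recursion by playing a path decomposition against a product formula is taken from the treatment of the pair $(\sR,\sL)$ in \cite{Llog,LSW}. There, the product formula comes from the theory of slowly recurrent sets. Here it is replaced by an averaged factorisation (Proposition \ref{factor}), in which none of the sets needs to be the range of a Markov chain. The underlying estimates use Lawler's method of bounding hitting probabilities through a lower bound on the Green's function summed along the path \cite{Lbook}. As in the volume and resistance estimates of \cite{CSW}, we ask for such bounds only on a good subset of the path, and we gain a better error probability by allowing for one long-range intersection.

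The same recursion applies when intersections are penalised rather than forbidden. This gives access to the Laplace transform of $N_n^{\alpha\beta}$, and leads to our second result.

\begin{theorem}\label{mr2}
For all $\alpha,\beta\in\{\sR,\sL,\sC\}$ with $(\alpha,\beta)\neq(\sR,\sR)$, there is a constant $b_{\alpha\beta}\in(0,\infty)$ such that $N_n^{\alpha\beta}/\varphi_{\alpha\beta}(n)$ converges in distribution to $b_{\alpha\beta}Z^2$, where $Z$ is a standard normal random variable.
\end{theorem}

We also find the long-range intersection probabilities, for which the constants are explicit.

\begin{theorem}\label{mr3}
Let $\alpha,\beta\in\{\sR,\sL,\sC\}$. As $n\to\infty$ along powers of two,
\[P\left(N_{2n}^{\alpha\beta}>N_n^{\alpha\beta}\right)\sim
\begin{cases}\dfrac{\theta_{\alpha\beta}\log2}{\log n},&(\alpha,\beta)\neq(\sC,\sC),\\[3mm]
\dfrac{\log 2}{2\log n\,\log\log n},&(\alpha,\beta)=(\sC,\sC).\end{cases}\]
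\end{theorem}

\begin{remark}
(a) The case excluded from Theorem \ref{mr2} is a result of Le Gall \cite{LG}. Hence the limit law is the same, up to a constant factor, for all six pairs.\\
(b) By Theorem \ref{mr3}, given that the two walks acquire a new common point between times $n$ and $2n$, their loop-erasures do so with probability tending to $1/3$. If only one walk is loop-erased, the limit is $2/3$, in agreement with \cite[Theorem 1.3]{LSW} and the remark following it.\\
(c) By Wilson's algorithm, the path from $0$ to infinity in the uniform spanning tree of $\Z^4$ has the law of the loop-erasure of $S$ (see \cite[Chapter 10]{LP}). The pair $(\sL,\sL)$ therefore describes the overlap of these paths in two independent trees.
\end{remark}

Section \ref{sec2} contains estimates on cut times and on intersections of simple random walks. These are used in Section \ref{sec3} to prove the factorisation, and in Section \ref{sec4} to relate $h(n)$ to a system of four walks. The three theorems are deduced in Section \ref{sec5}.

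Intervals of times are understood to be intervals of integers, and $0^0:=1$. The letters $c$ and $C$ stand for positive, finite constants that may differ between occurrences. They never depend on the penalisation parameters $q$ introduced below, and neither do the constants implicit in $O(\cdot)$.

\section{Cut time and intersection estimates}\label{sec2}

After recalling some known facts in Subsection \ref{sec21}, we show in Subsection \ref{sec22} that time scales differing by a large power of $\log n$ are almost independent. In Subsection \ref{sec23} we show that, at a given scale, the intersections of several walks are very likely to form at most one cluster.

\subsection{Notation and preliminary results}\label{sec21}

All walks are simple random walks on $\Z^4$, started from $0$ unless we say otherwise. Write $p_j(x):=P(S_j=x)$, $G_\ell(x):=\sum_{j\leq\ell}p_j(x)$ and $G:=G_\infty$. A site is even if the sum of its coordinates is even. The following estimates are standard; see \cite[Chapter 1]{Lbook} and \cite[Chapter 2]{LL}. For $j\geq1$,
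\begin{align}
&p_j(x)\leq Cj^{-2},\qquad G(x)\leq C(1+|x|)^{-2},\label{hk}\\
&p_j(x)=\frac{8}{\pi^2j^2}+O\left(\frac{1+|x|^2}{j^3}\right)\quad\text{if $j$ and $x$ have the same parity},\label{lclt}\\
&\sum_y|p_j(y)-p_j(y+x)|\leq C|x|j^{-1/2}\quad\text{if $x$ is even},\label{tv}\\
&P\left(\max_{i\leq j}|S_i|\geq r\right)\leq8e^{-r^2/(8j)}.\label{maxi}
\end{align}
By \eqref{lclt}, if $\ell$ is large and $|x|\leq\ell^{1/3}$, then $G_\ell(x)\geq c(1+|x|)^{-2}$.

Let $\overleftarrow{\omega}$ denote the time reversal of a finite path $\omega$. We will use three results of Lawler.
\begin{itemize}
\item[(F1)] For $k\geq0$,
\[P(k\text{ is a cut time of }S)=P\big(S'[0,k]\cap S(0,\infty)=\emptyset\big)\geq \frac{c}{\log(k+2)}.\]
(The true order is $(\log k)^{-1/2}$; see \cite{Lslow} and \cite[Section 2.2]{LSW}.)
\item[(F2)] For large $b$, the probability that $S$ has no cut time in $[b-b(\log b)^{-6},b]$ is at most $C\log\log b/\log b$; see \cite[Lemma 7.7.4]{Lbook}.
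\item[(F3)] If $\omega=S[0,k]$, then the sets $\sL(\overleftarrow{\omega})$ and $\sL(\omega)$ have the same law; see \cite[Lemma 7.2.1]{Lbook}.
\end{itemize}

The definition of a cut point is not quite symmetric in time, and so we need a fourth set,
\[\sC^*(\omega):=\{\omega_0\}\cup\{\omega_{k+1}:\ k\text{ is a cut time of $\omega$, other than its final time}\}.\]
For finite paths, $\sC^*(\omega)=\sC(\overleftarrow{\omega})$. We call $\sR,\sL,\sC,\sC^*$ the four \emph{types}, extend the notation $\alpha_n(S)$ and $N_n^{\alpha\beta}$ to all of them, and put $\sR^*:=\sR$ and $\sL^*:=\sL$.

\begin{lemma}\label{local}
Let $\alpha$ be a type, let $k$ be a cut time of a path $\omega$, and let $a\leq k<b$ be times of $\omega$. Then $\alpha(\omega[0,b])$ agrees with $\alpha(\omega)$ on $\omega[0,k]$. Moreover, if $\tilde\omega$ is the part of $\omega$ from time $a$ onwards, then $\alpha(\tilde\omega)$ agrees with $\alpha(\omega)$ on $\omega(k,\infty)$.
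\end{lemma}
\begin{proof}
The time $k$ is also a cut time for the two subpaths. For $\sR$ the claims are clear. The loop-erasure of a path with cut time $k$ is the concatenation of the loop-erasures of its part up to time $k$ and its part from time $k+1$, which deals with $\sL$. A time $j\leq k$ is a cut time if and only if $\omega[0,j]\cap\omega(j,k]=\emptyset$, and a time $j\geq k$ is a cut time if and only if $\omega(k,j]\cap\omega(j,\infty)=\emptyset$. This deals with $\sC$ and $\sC^*$.
\end{proof}

\subsection{Separation of scales}\label{sec22}

In the estimates that follow, $n$ is a sufficiently large power of two. We set
\[t:=\log n,\qquad\lambda:=\text{the smallest power of two exceeding }t^{1000},\qquad n_r:=n\lambda^{-r}\]
for $0\leq r\leq8$. A quantity that is $O(t^{-10})$, or an event with such a probability, is called \emph{negligible}.

\begin{lemma}\label{scales}
The following hold uniformly over $a\in[n_8,n]$.
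\begin{itemize}
\item[(a)] The events $\{S[0,a]\cap S[\lambda a,\infty)\neq\emptyset\}$ and $\{S[0,a]\cap S'[\lambda a,\infty)\neq\emptyset\}$ are negligible.
\item[(b)] The event that $S$ has no cut time in $[a,\lambda a)$ is negligible.
\item[(c)] Let $(S^v)_v$ be a fixed number of independent walks. If $\xi$ is a function of $(S^v[0,a])_v$ and $\xi'$ is a function of $(S^v[\lambda a,\infty))_v$, both with values in $[0,1]$, then $\mathrm{Cov}(\xi,\xi')$ is negligible.
\end{itemize}
\end{lemma}
\begin{proof}
For any integer $\mu\geq2$, \eqref{hk} gives
\begin{equation}\label{far}
P\big(S[0,a]\cap S[\mu a,\infty)\neq\emptyset\big)\leq C\sum_{j\leq a}\sum_{k\geq\mu a}(k-j)^{-2}\leq C/\mu,
\end{equation}
and the same bound holds for two independent walks. This proves (a).

For (b), let $\mu:=\lceil t^{10}\rceil$ and $a_i:=a\mu^i$, so that $a_{60}<\lambda a$. For $0\leq i<20$, consider the event that there is no $k\in[a_{3i+1},a_{3i+2}]$ with $S[a_{3i},k]\cap S(k,a_{3i+3}]=\emptyset$. These twenty events are independent, and by (F2), applied to the walk restarted at time $a_{3i}$, each has probability at most $Ct^{-1}\log t$. So, outside a negligible event, such a $k$ exists for some $i$. By \eqref{far}, outside a further negligible event, $S[0,a_j]\cap S[a_{j+1},\infty)=\emptyset$ for all $j<60$. Then $k$ is a cut time of $S$.

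For (c), the conditional expectation of $\xi'$ given the paths up to time $a$ has the form $g((S^v_a)_v)$. By \eqref{tv}, $|g(x)-g(y)|\leq C(\lambda a)^{-1/2}\sum_v|x_v-y_v|$ for any two possible values $x,y$ of $(S_a^v)_v$. Since $E|S_a|\leq\sqrt a$, the covariance is $O(\lambda^{-1/2})$.
\end{proof}

\subsection{Clusters of intersections}\label{sec23}

Set $s:=n_5$ and $\ell:=\lfloor\sqrt n\rfloor$, and define
\[\cZ=\cZ(S,S'):=\left\{(j,k)\in[s,2n]^2:\ S_j=S'_k\right\}.\]
This subsection is devoted to the following bounds.

\begin{proposition}\label{cluster}
\begin{itemize}
\item[(a)] For $1\leq r\leq10$, the probability that $\cZ$ contains $r$ pairs whose first coordinates, or whose second coordinates, are at mutual distances at least $s$ is at most $Ct^{-1-9(r-1)/10}\log t$.
\item[(b)] If $S''$ is a third independent walk, then $P(\cZ(S,S')\neq\emptyset,\ \cZ(S,S'')\neq\emptyset)\leq Ct^{-3/2}$.
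\item[(c)] Let $I\subseteq[s,2n]$ be a random set, determined by $S$, such that $P(j\in I+[0,\ell])\leq\varepsilon$ for every $j$. Then
\[P\big(j\in I\text{ for some }(j,k)\in\cZ\big)\leq C\varepsilon^{1/3}t^{-1}\log t+Ct^{-10}.\]
\end{itemize}
\end{proposition}

For the proof, let
\[f(x):=\sum_{k\geq s}p_k(x),\qquad U(x):=\sum_{j=0}^{3n}f(S_j-x).\]
Given $c_0>0$, we say that a time $j\in[0,2n]$ is \emph{good} if
\begin{equation}\label{good}
\sum_{i=0}^{\ell}G_\ell(S_{j+i}-S_j)\geq c_0t\qquad\text{and}\qquad U(S_j)\leq t^{1/10}.
\end{equation}

\begin{lemma}\label{goodlem}
For every integer $r\geq1$, $E(U(0)^r)\leq r!(C\log t)^r$. Furthermore, $c_0$ can be chosen so that, for every $K$, there is a constant $C_K$ with $P(j\text{ is not good})\leq C_Kt^{-K}$ for all $j\in[0,2n]$.
\end{lemma}
\begin{proof}
By \eqref{hk}, $\sup_xEU(x)\leq C\sum_{j\leq3n}(j+s)^{-1}\leq C\log t$. Expanding $U(0)^r$, ordering the $r$ times and applying the Markov property gives the moment bound. Splitting the walk at time $j$ shows that $U(S_j)$ is at most a sum of two random variables, each stochastically dominated by $U(0)$. By Markov's inequality, the probability that the second condition in \eqref{good} fails therefore decays faster than any power of $t$.

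For the first condition we may take $j=0$. Let $\tau_r:=\inf\{i:|S_i|\geq2^r\}$ and $R:=\lfloor\frac14\log_2\ell\rfloor$. Call $r\in[1,R]$ successful if $|S_{\tau_r+i}-S_{\tau_r}|\leq2^{r-1}$ for all $i\leq4^r$. Success implies $\tau_r+4^r<\tau_{r+1}$, so whether it occurs is determined by time $\tau_{r+1}$. By the strong Markov property, the successes are independent, and each has probability at least $c$. Hence there are at least $cR$ of them, except with probability $Ce^{-cR}$. Also, $P(\tau_{R+1}>\ell)\leq P(|S_\ell|\leq2\ell^{1/4})\leq C/\ell$. When $\tau_{R+1}\leq\ell$, each successful $r$ contributes at least $4^r\cdot c4^{-r}$ to the sum in \eqref{good}. Since $R\geq ct$, the first condition fails with probability at most $Cn^{-c}$ if $c_0$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cluster}]
The probability that some $(j,k)\in\cZ$ has $j$ not good is at most
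\[\sum_{j\leq2n}P(j\text{ is not good})\sum_{k\geq s}Ck^{-2}\leq CC_K\lambda^5t^{-K},\]
which is negligible for $K$ large. Thus we need only consider good times.

Condition on $S$, let $I\subseteq[0,2n]$, and start $S'$ from an arbitrary site $y$. Let $\tau$ be the first time $k\geq s$ such that $S'_k=S_j$ for some good $j\in I$. On $\{\tau<\infty\}$, fix such a $j$. By the strong Markov property and \eqref{good}, the conditional expected number of pairs $(j',k')\in[j,j+\ell]\times[\tau,\tau+\ell]$ with $S_{j'}=S'_{k'}$ is at least $c_0t$. All these pairs belong to $(I+[0,\ell])\times[s,\infty)$, and so
\begin{equation}\label{hit}
P_y(\tau<\infty\mid S)\leq\frac1{c_0t}\sum_{j\in I+[0,\ell]}f(S_j-y)\leq\frac{U(y)}{c_0t}.
\end{equation}

For (a), by symmetry it suffices to consider second coordinates. Take $I=[0,2n]$ and $\sigma_0:=0$, and let $\sigma_{i+1}$ be the first time $k\geq\sigma_i+s$ such that $S'_k=S_j$ for a good $j$. If $i\geq1$ and $\sigma_i<\infty$, then $U(S'_{\sigma_i})\leq t^{1/10}$. Repeated use of \eqref{hit} gives
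\[P(\sigma_r<\infty\mid S)\leq\frac{U(0)}{c_0t}\left(\frac{t^{1/10}}{c_0t}\right)^{r-1},\]
and we conclude by taking expectations. For (b), the two events are conditionally independent given $S$, so their intersection has probability at most $E(U(0)^2)/(c_0t)^2+Ct^{-10}$. For (c), \eqref{hk} implies $E(G(S_j)^{3/2})\leq Cj^{-3/2}$. Since $f\leq G$, H\"older's inequality yields
\[E\sum_{j\in I+[0,\ell]}f(S_j)\leq C\varepsilon^{1/3}\sum_{j=s}^{3n}j^{-1}\leq C\varepsilon^{1/3}\log t,\]
and the claim follows from the first inequality in \eqref{hit}.
\end{proof}

For a finite family $(S^v)_v$ of independent walks, let $H(a,b)$ be the event that $S^v_j=S^w_k$ for some $v\neq w$ and some $j,k\geq0$ with $a<j\vee k\leq b$. In this case we say that the pair $\{v,w\}$ realises $H(a,b)$.

\begin{corollary}\label{once}
With constants depending only on the number of walks,
\[P\big(H(n_4,2n)\big)\leq Ct^{-1}\log t,\qquad P\big(H(n_4,n)\cap H(n,2n)\big)\leq Ct^{-3/2},\]
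and the probability that two different pairs realise $H(n_4,2n)$ is at most $Ct^{-3/2}$.
\end{corollary}
\begin{proof}
By Lemma \ref{scales}(a), outside a negligible event, every $(j,k)$ with $S^v_j=S^w_k$ and $n_4<j\vee k\leq2n$ belongs to $\cZ(S^v,S^w)$. The first bound is then Proposition \ref{cluster}(a) with $r=1$. The last one follows from Proposition \ref{cluster}(b) for pairs that share a walk, and from independence for disjoint pairs. Finally, suppose that the same pair realises $H(n_4,n)$ and $H(n,2n)$. Then either the event of Proposition \ref{cluster}(a) with $r=2$ occurs, or there is an intersection with $n<j\vee k\leq n+s$. The latter has probability at most $Cs/n$ by \eqref{hk}.
\end{proof}

\section{Factorisation of avoidance probabilities}\label{sec3}

In this section we show that avoidance constraints on different pairs of walks act almost independently at each scale. A \emph{system} consists of:
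\begin{itemize}
\item a finite family $(S^v)_v$ of at least two independent walks;
\item a set $\mathcal{V}$ of indices, whose walks are forbidden to return to $0$;
\item a set of constraints $\gamma=(v,w,\alpha,\beta,q)$, where $v\neq w$, $\alpha$ and $\beta$ are types and $q\in(0,1]$, with at most one constraint for each unordered pair $\{v,w\}$.
\end{itemize}
Its weight and mean weight at time $k$ are
\begin{equation}\label{weight}
X_k:=\prod_{v\in\mathcal V}\one_{\{0\notin S^v[1,k]\}}\prod_{\gamma}(1-q)^{|\alpha_k(S^v)\cap\beta_k(S^w)|},\qquad u(k):=EX_k.
\end{equation}
Both are non-increasing in $k$. Given a vector of lengths $\bk=(k_v)_v$, we define $X^\bk$ in the same way, but with $S^v[1,k_v]$ in place of $S^v[1,k]$, and with $\alpha(S^v[0,k_v])\setminus\{0\}$ in place of $\alpha_k(S^v)$ for each walk and type. Also, let
\[h_q^{\alpha\beta}(n):=E\left(1-(1-q)^{N_{2n}^{\alpha\beta}-N_n^{\alpha\beta}}\right),\]
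and write $h_\gamma:=h^{\alpha\beta}_q$ for a constraint $\gamma$ as above. By Corollary \ref{once},
\begin{equation}\label{hsmall}
h_q^{\alpha\beta}(n)\leq Ct^{-1}\log t.
\end{equation}

\begin{proposition}\label{factor}
Suppose that a system satisfies
\begin{equation}\label{apriori}
u(k)\geq c_1(\log k)^{-5}\qquad\text{for all }k\geq2.
\end{equation}
Then
\begin{equation}\label{fac1}
\log\frac{u(2n)}{u(n)}=-\sum_\gamma h_\gamma(n)+O(t^{-3/2}),
\end{equation}
and, whenever $n_3\leq k_v\leq n$ for all $v$,
\begin{equation}\label{fac2}
EX^\bk=u(n)\left(1+O(t^{-1}\log t)\right).
\end{equation}
The implicit constants, and how large $n$ must be, depend only on $c_1$ and the number of walks.
\end{proposition}

We prepare for the proof with three lemmas, the first two of which do not require \eqref{apriori}. Write $X_{2n}=X_nY$, where
\[Y:=\prod_{v\in\mathcal V}\one_{\{0\notin S^v(n,2n]\}}\prod_\gamma(1-q)^{|\alpha_{2n}(S^v)\cap\beta_{2n}(S^w)|-|\alpha_n(S^v)\cap\beta_n(S^w)|}.\]
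A return to $0$ is an intersection with the starting point of another walk, and so $Y=1$ outside $H(n,2n)$.

\begin{lemma}\label{decouple}
The covariance of $X_{n_4}$ and $Y$ is negligible. So is the covariance of $X_{n_8}$ and $\one_A$, where $A$ is either $H(n_4,n)$ or $H(n_4,n)\cap H(n,2n)$.
\end{lemma}
\begin{proof}
Take $r=0$ and $\xi'=Y$ in the first case, and $r=4$ and $\xi'=\one_A$ in the second. By Lemma \ref{scales}(a),(b), the following hold outside a negligible event:
\begin{itemize}
\item every walk has a cut time in $[n_{r+4},n_{r+3})$ and another in $[n_{r+2},n_{r+1})$;
\item a site that is visited by some walk after time $n_r$ is visited by no walk up to time $n_{r+1}$.
\end{itemize}
Suppose they do. By Lemma \ref{local}, $X_{n_{r+4}}$ is unchanged if each $\alpha(S^v)$ is replaced by $\alpha(S^v[0,n_{r+3}])$. On the other hand, $\xi'$ involves only sites that are visited by some walk after time $n_r$. The visiting times of such a site and, by Lemma \ref{local}, its membership of each $\alpha(S^v)$ can be read off from the paths $S^v[n_{r+2},\infty)$. Thus, outside a negligible event, $X_{n_{r+4}}$ and $\xi'$ coincide with random variables to which Lemma \ref{scales}(c) applies with $a=n_{r+3}$.
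\end{proof}

\begin{lemma}\label{finite}
Let $X$ be either $X_n$, or $X^\bk$ with $n_3\leq k_v\leq n$ for all $v$. Then
\[-Ct^{-10}\leq u(n_4)-EX\leq Cu(n_8)\,t^{-1}\log t+Ct^{-10}.\]
\end{lemma}
\begin{proof}
Outside a negligible event, every walk has a cut time in $[n_4,n_3)$. By Lemma \ref{local}, each set $\alpha(S^v[0,k_v])$ then agrees with $\alpha(S^v)$ on $S^v[0,n_4]$. Hence every common point or return that is penalised in $X_{n_4}$ is also penalised in $X$, and any further one forces $H(n_4,n)$ to occur. It follows that
\[0\leq X_{n_4}-X\leq X_{n_8}\one_{H(n_4,n)}.\]
Now take expectations, and apply Lemma \ref{decouple} and Corollary \ref{once}.
\end{proof}

\begin{lemma}\label{doubling}
Under \eqref{apriori}, $u(n_8)\leq2u(n)$ for all $n$ exceeding a threshold that depends only on $c_1$ and the number of walks.
\end{lemma}
\begin{proof}
By Lemma \ref{decouple} and Corollary \ref{once},
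\[u(n)-u(2n)\leq E\big(X_{n_4}(1-Y)\big)\leq Cu(n_4)\,t^{-1}\log t+Ct^{-10}.\]
Write $u_i:=u(2^i)$ and $g(i):=\lfloor i^{1/4}\rfloor$. For $n=2^i$ with $i$ large, $\lambda^8\leq2^{g(i)}$. Hence it suffices to prove that
\begin{equation}\label{goal}
u_{j-g(j)}\leq2u_j
\end{equation}
for all large $j$. Using \eqref{apriori} to absorb the negligible term above, we know that
\begin{equation}\label{step}
u_j-u_{j+1}\leq j^{-1/2}u_{j-g(j)}\qquad\text{for all large }j.
\end{equation}

Let $i_0$ be large. There is an $i\in[i_0,2i_0]$ with $u_{i-2g(i)}\leq2u_i$, for otherwise iteration would give $u_{2i_0}\leq2^{-ci_0^{3/4}}$, contradicting \eqref{apriori}. By monotonicity, \eqref{goal} holds for $j\in[i-g(i),i]$. Suppose that it holds for all $j\in[i-g(i),i')$, where $i'>i$. For these $j$, \eqref{step} gives $u_{j+1}\geq(1-2j^{-1/2})u_j$. Since $i'-g(i')\geq i-g(i)$, we may multiply these inequalities over $j\in[i'-g(i'),i')$, and find that $u_{i'}\geq\frac12u_{i'-g(i')}$. Thus \eqref{goal} holds for all $j\geq i$, by induction.
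\end{proof}

\begin{proof}[Proof of Proposition \ref{factor}]
By \eqref{apriori}, a negligible quantity is $O(t^{-5}u(n))$. Lemmas \ref{finite} and \ref{doubling} therefore show that
\begin{equation}\label{n4}
u(n_4)=u(n)\left(1+O(t^{-1}\log t)\right),
\end{equation}
and also give \eqref{fac2}. Next, write
\[u(n)-u(2n)=E\big(X_{n_4}(1-Y)\big)-E\big((X_{n_4}-X_n)(1-Y)\big).\]
The random variable in the last expectation lies between $0$ and $X_{n_8}\one_{H(n_4,n)\cap H(n,2n)}$. By Lemmas \ref{decouple} and \ref{doubling} and Corollary \ref{once}, its mean is $O(t^{-3/2}u(n))$. By Lemma \ref{decouple}, the first expectation equals $u(n_4)E(1-Y)$ up to a negligible error.

It remains to evaluate $E(1-Y)$. A return to $0$ after time $n$ is a negligible event. Two of the factors of $Y$ indexed by constraints can both differ from $1$ only if two different pairs realise $H(n,2n)$. So Corollary \ref{once} gives $E(1-Y)=\sum_\gamma h_\gamma(n)+O(t^{-3/2})$. Together with \eqref{hsmall} and \eqref{n4}, this yields
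\[u(2n)=u(n)\Big(1-\sum_\gamma h_\gamma(n)+O(t^{-3/2})\Big),\]
and \eqref{fac1} follows on taking logarithms.
\end{proof}

\section{Long-range intersection probabilities}\label{sec4}

Our next task is to express $h_q^{\alpha\beta}$ through the mean weight of a system. Let $\alpha,\beta\in\{\sR,\sL,\sC\}$ and $q\in(0,1]$. We say that $(\alpha,\beta,q)$ is \emph{admissible} if $q=1$ or $\beta\neq\sR$. We consider the following mean weights, where $V,W,V',W'$ are independent walks.
\begin{itemize}
\item $e_q^{\alpha\beta}(k):=E((1-q)^{N_k^{\alpha\beta}})$ is the mean weight for two walks with a single constraint.
\item $\rho_\alpha(k)$ is the mean weight for the walks $V,W$, where $V$ is forbidden to return to $0$. There is no constraint if $\alpha=\sR$, the constraint $(V,W,\sR,\sL,1)$ if $\alpha=\sL$, and the constraint $(V,W,\sR,\sR,1)$ if $\alpha=\sC$.
\item $\Pi_q^{\alpha\beta}(k)$ is the mean weight for all four walks. The pair $(V,W)$ is subject to the rules defining $\rho_\alpha$, the pair $(V',W')$ is subject to those defining $\rho_\beta$, and there are two further constraints, $(V,V',\alpha,\beta,q)$ and $(V,W',\alpha,\beta^*,q)$.
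\end{itemize}
By (F1), both $e_q^{\alpha\beta}(k)$ and $\rho_\alpha(k)$ are at least $c/\log(k+2)$, and so satisfy \eqref{apriori}.

\begin{proposition}\label{longrange}
Let $(\alpha,\beta,q)$ be admissible and $\kappa:=4\pi^{-2}\log2$. Then $\Pi_q^{\alpha\beta}$ satisfies \eqref{apriori} with a universal constant $c_1$, and each of $h_q^{\alpha\beta}(n)$ and $h_q^{\alpha\beta^*}(n)$ is equal to
\[\kappa q\,\Pi_q^{\alpha\beta}(n)+O(t^{-5/4}).\]
\end{proposition}

The first step is to reduce to short pieces of the walks, whose relative position is almost uniformly distributed. Let $m$ be the power of two in $[nt^{-3},2nt^{-3})$, put $\omega:=S[0,m]$ and $\omega':=S'[0,m]$, and, for any two types, define
\[\psi_q^{\alpha\beta}(x):=E\left(1-(1-q)^{|\alpha(\omega)\cap(x+\beta(\omega'))|}\right).\]

\begin{lemma}\label{blocks}
For any types $\alpha,\beta$ and any $q\in(0,1]$,
\[h_q^{\alpha\beta}(n)=\frac{2\kappa}{m^2}\sum_{x\ \mathrm{even}}\psi_q^{\alpha\beta}(x)+O(t^{-5/4}).\]
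\end{lemma}
\begin{proof}
Introduce the blocks $I_a:=[am,(a+1)m]$ and the index set
\[\cD:=\{(a,b):\ 0\leq a,b<2n/m,\ a\vee b\geq n/m\}.\]
We will compare
\[D:=1-(1-q)^{N_{2n}^{\alpha\beta}-N_n^{\alpha\beta}}\quad\text{with}\quad D':=\sum_{(a,b)\in\cD}\left(1-(1-q)^{|\alpha(S[I_a])\cap\beta(S'[I_b])|}\right).\]
Let $w:=\lfloor mt^{-2}\rfloor$, so that $w\geq s$ and $w\geq nt^{-5}/2$. Call $I_a$ \emph{defective} for a walk if that walk has no cut time in $[am,am+w]$, or has none in $[(a+1)m-w,(a+1)m-1]$. By (F2), this has probability at most $Ct^{-1}\log t$. Put
\[\cZ^+:=\{(j,k)\in[0,2n]^2:\ S_j=S'_k,\ j\vee k\geq n\},\]
and let $B$ be the event that at least one of the following occurs:
\begin{itemize}
\item[(i)] some pair in $\cZ^+$ has a coordinate within distance $w$ of $m\Z$;
\item[(ii)] two pairs in $\cZ$ differ by at least $s$ in some coordinate;
\item[(iii)] for some $(j,k)\in\cZ$, either $j$ is in a block that is defective for $S$, or $k$ is in a block that is defective for $S'$.
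\end{itemize}
By \eqref{hk} and a union bound, (i) has probability at most $Cw/m\leq Ct^{-2}$. We bound (ii) by Proposition \ref{cluster}(a) with $r=2$, and (iii) by Proposition \ref{cluster}(c) with $\varepsilon=Ct^{-1}\log t$. Altogether, $P(B)\leq Ct^{-5/4}$.

We claim that $D=D'$ on $B^c$. Every site counted in $D$ or $D'$ is of the form $S_j=S'_k$ with $(j,k)\in\cZ^+$, so we may assume that $\cZ^+\neq\emptyset$. Since (i) and (ii) fail, $\cZ^+$ is contained in $\cZ$, and it meets $I_a\times I_b$ for exactly one $(a,b)\in\cD$. Since (i) and (iii) fail, $S$ has cut times $k_1,k_2$ with
\[am\leq k_1<j<k_2<(a+1)m\qquad\text{for all }(j,k)\in\cZ^+.\]
Each of these sites $S_j$ is visited by $S$ only during $(k_1,k_2]$ and, by two applications of Lemma \ref{local}, belongs to $\alpha(S)$ if and only if it belongs to $\alpha(S[I_a])$. The same is true for $S'$, $\beta$ and $I_b$. As $(a\vee b)m\geq n$, none of these sites lies in $S[0,n]\cap S'[0,n]$. Hence $N^{\alpha\beta}_{2n}-N^{\alpha\beta}_n=|\alpha(S[I_a])\cap\beta(S'[I_b])|$, which proves the claim.

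To control $D'$ on $B$, let $J$ be the number of $(a,b)\in\cD$ for which $I_a\times I_b$ meets $\cZ^+$. Then $D'\leq J\leq4t^6$. If $J>400$, then one of the two indices takes more than twenty values, and so $\cZ^+$ contains ten pairs whose corresponding coordinates are at mutual distances at least $m\geq s$. The event $\{\cZ^+\not\subseteq\cZ\}$ is negligible by Lemma \ref{scales}(a). Thus Proposition \ref{cluster}(a) with $r=10$ gives $P(J>400)\leq Ct^{-9}$, and
\[|ED-ED'|\leq401P(B)+4t^6P(J>400)\leq Ct^{-5/4}.\]

Finally we compute $ED'$. The displacement $S'_{bm}-S_{am}$ has law $p_{(a+b)m}$ and is independent of the increments of $S$ in $I_a$ and of $S'$ in $I_b$. Therefore
\[ED'=\sum_{(a,b)\in\cD}\ \sum_{x\ \mathrm{even}}p_{(a+b)m}(x)\,\psi_q^{\alpha\beta}(x).\]
By \eqref{maxi}, $\psi_q^{\alpha\beta}(x)\leq Ce^{-c|x|^2/m}$. Hence $\sum_x\psi_q^{\alpha\beta}(x)\leq Cm^2$ and $\sum_x(1+|x|^2)\psi_q^{\alpha\beta}(x)\leq Cm^3$. Inserting \eqref{lclt}, we obtain
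\[ED'=\frac8{\pi^2m^2}\sum_{(a,b)\in\cD}\frac1{(a+b)^2}\sum_{x\ \mathrm{even}}\psi_q^{\alpha\beta}(x)+O(m/n).\]
The sum over $\cD$ is within $O(m/n)$ of $2\int_1^2\int_0^y(y+z)^{-2}\,dz\,dy=\log2$, and $m/n\leq2t^{-3}$. This completes the proof.
\end{proof}

The second step is an exact identity. For $0\leq j,k\leq m$, let $Q(j,k)$ be the value of $EX^\bk$ for the system defining $\Pi_q^{\alpha\beta}$, when the lengths of $V,W,V',W'$ are $m-j$, $j$, $m-k$, $k$, respectively.

\begin{lemma}\label{last}
If $(\alpha,\beta,q)$ is admissible, then
\[\sum_{x\ \mathrm{even}}\psi_q^{\alpha\beta}(x)=q\sum_{\substack{0\leq j,k\leq m\\ j+k\ \mathrm{even}}}Q(j,k),\]
and the same identity holds without the two parity restrictions.
\end{lemma}
\begin{proof}
Let $T_\alpha(\omega)$ be the set of $j\in[0,m]$ such that $\omega(j,m]$ avoids
\[\{\omega_j\}\ \text{ if }\alpha=\sR,\qquad\sL(\omega[0,j])\ \text{ if }\alpha=\sL,\qquad\omega[0,j]\ \text{ if }\alpha=\sC.\]
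These are the last visiting times of the sites of $\alpha(\omega)$, so $j\mapsto\omega_j$ is a bijection from $T_\alpha(\omega)$ to $\alpha(\omega)$. Directly from the definitions, if $j\in T_\alpha(\omega)$, then
\begin{equation}\label{split}
\alpha(\omega)=\alpha(\omega[0,j])\cup\alpha(\omega[j,m]),\qquad\alpha(\omega[j,m])=\{\omega_i:\ i\in T_\alpha(\omega),\ i\geq j\}.
\end{equation}
Moreover, if $\alpha\neq\sR$, the two sets in the union have only $\omega_j$ in common.

For each $x$, order the sites of $\alpha(\omega)\cap(x+\beta(\omega'))$ by their times in $T_\alpha(\omega)$, and apply the identity $1-(1-q)^N=q\sum_{r=0}^{N-1}(1-q)^r$. Choosing $x$ and one of these sites is the same as choosing $(j,k)\in T_\alpha(\omega)\times T_\beta(\omega')$ and setting $x=\omega_j-\omega'_k$. This $x$ is even exactly when $j+k$ is. It follows that
\begin{equation}\label{palm}
\sum_{x\ \mathrm{even}}\psi_q^{\alpha\beta}(x)=q\sum_{j+k\ \mathrm{even}}E\left(\one_{\{j\in T_\alpha(\omega),\ k\in T_\beta(\omega')\}}(1-q)^{r(j,k)}\right),
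\end{equation}
and likewise without the parity restrictions. Here $r(j,k)$ is the number of $i\in T_\alpha(\omega)$ with $i>j$ and $\omega_i-\omega_j\in\beta(\omega')-\omega'_k$.

Fix $j,k$. Set $V_i:=\omega_{j+i}-\omega_j$ and $W_i:=\omega_{j-i}-\omega_j$, and define $V',W'$ similarly from $\omega'$ and $k$. These are independent walks of the lengths used to define $Q(j,k)$. The condition $j\in T_\alpha(\omega)$ says that, at positive times, $V$ avoids $\{0\}$, $\sL(\overleftarrow{W})$ or $\sR(W)$, according as $\alpha$ is $\sR$, $\sL$ or $\sC$. The condition $k\in T_\beta(\omega')$ has the analogous meaning. When both hold, \eqref{split} gives
\[r(j,k)=\left|\big(\alpha(V)\setminus\{0\}\big)\cap\left(\beta(V')\cup\beta\big(\overleftarrow{W'}\big)\right)\right|.\]
By admissibility, either $q=1$, or the two sets in this union share only the origin. In both cases,
\[(1-q)^{r(j,k)}=(1-q)^{|(\alpha(V)\setminus\{0\})\cap\beta(V')|}\,(1-q)^{|(\alpha(V)\setminus\{0\})\cap\beta(\overleftarrow{W'})|}.\]
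If $\beta\in\{\sR,\sC\}$, then $\beta(\overleftarrow{W'})=\beta^*(W')$. If $\beta=\sL$, then $W'$ enters the expectation in \eqref{palm} only through the set $\sL(\overleftarrow{W'})$, which (F3) allows us to replace by $\sL(W')$. The same applies to $W$ if $\alpha=\sL$. After these replacements, the expectation is $Q(j,k)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{longrange}]
Call $(j,k)\in[0,m]^2$ \emph{central} if $j$, $k$, $m-j$ and $m-k$ are all at least $n_3$. The proportion of pairs that are not central is negligible.

We start with \eqref{apriori}. Since $\Pi_q^{\alpha\beta}\geq\Pi_1^{\alpha\beta}$, we may take $q=1$ for this part. Let $F(x):=|\alpha(\omega)\cap(x+\beta(\omega'))|$. By (F1),
\[\sum_xEF(x)=E|\alpha(\omega)|\,E|\beta(\omega')|\geq\big(E|\sC(\omega)|\big)^2\geq cm^2t^{-2}.\]
By \eqref{hk},
\[\sum_xE(F(x)^2)\leq\sum_{0\leq j,j',k,k'\leq m}P(S_j-S_{j'}=S'_k-S'_{k'})\leq Cm^2\sum_{0\leq a,b\leq m}p_{a+b}(0)\leq Cm^2t.\]
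The Cauchy--Schwarz inequality now gives $\sum_x\psi_1^{\alpha\beta}(x)=\sum_xP(F(x)>0)\geq cm^2t^{-5}$. By Lemma \ref{last}, some central pair has $Q(j,k)\geq ct^{-5}$. The first inequality of Lemma \ref{finite} then shows that $\Pi_1^{\alpha\beta}(n_4)\geq ct^{-5}$. This holds for all large powers of two $n$, and $n_4\geq\sqrt n$, so \eqref{apriori} follows by monotonicity.

We may now apply \eqref{fac2} for any admissible $q$. It gives $Q(j,k)=\Pi_q^{\alpha\beta}(n)(1+O(t^{-1}\log t))$ for all central pairs. Hence, by Lemmas \ref{blocks} and \ref{last},
\[h_q^{\alpha\beta}(n)=\kappa q\,\Pi_q^{\alpha\beta}(n)\left(1+O(t^{-1}\log t)\right)+O(t^{-5/4}).\]
In view of \eqref{hsmall}, this implies $q\,\Pi_q^{\alpha\beta}(n)\leq Ct^{-1}\log t$, and so the first error term can be absorbed into the second.

For the statement about $h_q^{\alpha\beta^*}$, only $\beta=\sC$ needs attention. We have $\sC^*(\omega')=\omega'_m+\sC(\tilde\omega)$, where $\tilde\omega_i:=\omega'_{m-i}-\omega'_m$ is again an $m$-step walk. Since $\omega'_m$ is even, a change of variables inside the expectation shows that $\psi_q^{\alpha\sC^*}$ and $\psi_q^{\alpha\sC}$ have the same sum over even $x$. Lemma \ref{blocks} thus gives $h_q^{\alpha\sC^*}(n)=h_q^{\alpha\sC}(n)+O(t^{-5/4})$.
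\end{proof}

\section{Intersections of loop-erasures and cut points}\label{sec5}

We now combine Propositions \ref{factor} and \ref{longrange} into a recursion and solve it. For $\alpha,\beta\in\{\sR,\sL,\sC\}$, define
\[M_i^{\alpha\beta}:=\sum_{j=0}^{i-1}\rho_\alpha(2^j)\rho_\beta(2^j).\]
The superscript $\alpha\beta$ will be dropped when the pair is fixed.

\begin{proposition}\label{solve}
Suppose that $M_i\to\infty$. Then the following hold as $i\to\infty$.
\begin{itemize}
\item[(a)] There is a constant $\Lambda\in(0,\infty)$ such that $e_1(2^i)^{-2}\sim2\kappa\Lambda M_i$.
\item[(b)] $h_1(2^i)=(1+o(1))\dfrac{M_{i+1}-M_i}{2M_i}+O(i^{-5/4})$.
\item[(c)] If $\beta\neq\sR$, then $N_{2^i}/M_i$ converges in distribution to $\kappa Z^2$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $(\alpha,\beta,q)$ be admissible and $n=2^i$. Set $r_\sR:=0$, $r_\sL:=h_1^{\sR\sL}(n)$ and $r_\sC:=h_1^{\sR\sR}(n)$. Proposition \ref{factor} applies to all three systems of Section \ref{sec4}. Up to errors of order $i^{-3/2}$, it gives
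\begin{align}
\log\frac{e_q(2n)}{e_q(n)}&=-h_q^{\alpha\beta}(n),\qquad\qquad\log\frac{\rho_\alpha(2n)}{\rho_\alpha(n)}=-r_\alpha,\label{rates}\\
\log\frac{\Pi_q(2n)}{\Pi_q(n)}&=-r_\alpha-r_\beta-h_q^{\alpha\beta}(n)-h_q^{\alpha\beta^*}(n).\notag
\end{align}
Define
\[\Lambda_q(i):=\frac{\Pi_q(2^i)}{\rho_\alpha(2^i)\rho_\beta(2^i)e_q(2^i)^2}.\]
By Proposition \ref{longrange}, $h_q^{\alpha\beta^*}(n)-h_q^{\alpha\beta}(n)=O(i^{-5/4})$, and so $\log\Lambda_q(i+1)-\log\Lambda_q(i)=O(i^{-5/4})$. These errors are summable. Hence, for $i_0$ large,
\begin{equation}\label{lambda}
\Lambda_q(i)=\Lambda_q(i_0)\left(1+O(i_0^{-1/4})\right)\qquad\text{for all }i\geq i_0.
\end{equation}
In particular, $\Lambda_1(i)$ converges to a limit $\Lambda\in(0,\infty)$.

Put $y_q(i):=e_q(2^i)^{-2}$. By \eqref{rates}, \eqref{hsmall} and Proposition \ref{longrange},
\[y_q(i+1)=y_q(i)\left(1+2\kappa q\,\Pi_q(2^i)+O(i^{-5/4})\right).\]
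Since
\begin{equation}\label{product}
y_q(i)\,\Pi_q(2^i)=\Lambda_q(i)(M_{i+1}-M_i),
\end{equation}
this is a linear recursion:
\[y_q(i+1)=\left(1+O(i^{-5/4})\right)y_q(i)+2\kappa q\,\Lambda_q(i)(M_{i+1}-M_i).\]
Iterating it from $i_0$ and using \eqref{lambda}, we obtain, uniformly in $i\geq i_0$ and in admissible $q$,
\begin{equation}\label{solution}
y_q(i)=\left(1+O(i_0^{-1/4})\right)\Big(y_q(i_0)+2\kappa q\,\Lambda_q(i_0)(M_i-M_{i_0})\Big).
\end{equation}

Take $q=1$ in \eqref{solution}, divide by $M_i$, and let $i\to\infty$ and then $i_0\to\infty$. This proves (a). By (a) and \eqref{product}, $\kappa\Pi_1(2^i)\sim(M_{i+1}-M_i)/(2M_i)$, so (b) follows from Proposition \ref{longrange}.

For (c), every $q\in(0,1]$ is admissible. With $i_0$ fixed and $q\to0$, dominated convergence gives $y_q(i_0)\to1$. It also gives $\Pi_q(2^{i_0})\to\rho_\alpha(2^{i_0})\rho_\beta(2^{i_0})$, because $(V,W)$ and $(V',W')$ are independent. Thus $\Lambda_q(i_0)\to1$. Given $z>0$, apply \eqref{solution} with $q=q_i:=1-e^{-z/M_i}$, and again let $i\to\infty$ and then $i_0\to\infty$. We find that $y_{q_i}(i)\to1+2\kappa z$, that is,
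\[E\left(e^{-zN_{2^i}/M_i}\right)\to(1+2\kappa z)^{-1/2}=E\left(e^{-z\kappa Z^2}\right).\]
The continuity theorem for Laplace transforms yields (c).
\end{proof}

The same proposition determines the quantities $\rho_\alpha$ that enter it.

\begin{lemma}\label{density}
For each $\alpha\in\{\sR,\sL,\sC\}$, there is a constant $c_\alpha\in(0,\infty)$ such that $\rho_\alpha(2^i)\sim c_\alpha i^{-\delta_\alpha}$.
\end{lemma}
\begin{proof}
For $\alpha=\sR$, this is the transience of the walk. By \eqref{rates}, the logarithms of the two ratios
\[\frac{\rho_\sC(2^i)}{e_1^{\sR\sR}(2^i)}\qquad\text{and}\qquad\frac{\rho_\sL(2^i)}{e_1^{\sR\sL}(2^i)}\]
have summable increments, so both ratios converge to limits in $(0,\infty)$. Since $M_i^{\sR\sR}\sim c_\sR^2\,i$, Proposition \ref{solve}(a) gives $\rho_\sC(2^i)\sim c_\sC i^{-1/2}$.

Now let $M_i=M_i^{\sR\sL}$, which diverges because $\rho_\sL\geq\rho_\sC$. By Proposition \ref{solve}(a),
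\[M_{i+1}-M_i=\rho_\sR(2^i)\rho_\sL(2^i)\sim cM_i^{-1/2}.\]
Hence $M_{i+1}^{3/2}-M_i^{3/2}$ converges to a positive limit, and $M_i\sim ci^{2/3}$. Substituting back gives $\rho_\sL(2^i)\sim c_\sL i^{-1/3}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{mr1}, \ref{mr2} and \ref{mr3}]
By Lemma \ref{density}, $M_{i+1}^{\alpha\beta}-M_i^{\alpha\beta}\sim c_\alpha c_\beta\,i^{2\theta_{\alpha\beta}-1}$. Therefore
\[M_i^{\alpha\beta}\sim\frac{c_\alpha c_\beta}{2\theta_{\alpha\beta}}\,i^{2\theta_{\alpha\beta}}\quad\text{if }(\alpha,\beta)\neq(\sC,\sC),\qquad M_i^{\sC\sC}\sim c_\sC^2\log i.\]
In every case $M_i^{\alpha\beta}$ diverges, and is asymptotic to a constant multiple of $\varphi_{\alpha\beta}(2^i)$. Along powers of two, Theorem \ref{mr1} is now Proposition \ref{solve}(a). Likewise, Theorem \ref{mr2} is Proposition \ref{solve}(c), since by exchanging the two walks we may assume that $\beta\neq\sR$. Both statements extend to all $n$, because $N_n^{\alpha\beta}$ is non-decreasing in $n$ and $\varphi_{\alpha\beta}(2n)\sim\varphi_{\alpha\beta}(n)$.

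Finally, $P(N_{2n}^{\alpha\beta}>N_n^{\alpha\beta})=h_1^{\alpha\beta}(n)$. By Proposition \ref{solve}(b), for $n=2^i$ this is asymptotic to $\theta_{\alpha\beta}/i$ if $(\alpha,\beta)\neq(\sC,\sC)$, and to $1/(2i\log i)$ otherwise. As $i=\log n/\log2$, this is Theorem \ref{mr3}.
\end{proof}

\end{document}
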